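# Crystallization of the electroweak vacuum and of the Abrikosov vortex lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the hexagonal vortex lattice is the exact ground state of the classical Weinberg–Salam model for all magnetic fields in an interval above the critical field, provided $M_H>M_Z$. The competitors are arbitrary configurations on arbitrary flat tori. The interval does not depend on the torus, and only the lattice attains the bound. In particular, the lattice is energetically stable under compactly supported three-dimensional perturbations of any size. The same proof gives Abrikosov's lattice conjecture for the full Ginzburg–Landau functional, for every $\kappa>1/\sqrt2$ and all fields in an interval below $H_{c2}$. The external input is the recent Fourier certificate for the universal optimality of the triangular lattice.

## 1. Introduction

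### 1.1 The result

A *configuration* on a flat two-dimensional torus $T$ consists of a Hermitian vector bundle, a unitary connection and a section, the last two of class $H^1$. We identify it with its gauge-periodic lift to $\mathbb R^2=\mathbb C$. The average over $T$ is written $\langle\cdot\rangle$.

**Weinberg–Salam (WS).** The bundle has rank two. Write $i[\mathcal D_1,\mathcal D_2]=\frac12(Y+\vec F\cdot\vec\tau)$, where $\vec\tau$ are the Pauli matrices. The energy density is
$$\mathcal E=|\mathcal D\Phi|^2+\frac{|\vec F|^2}{2g^2}+\frac{Y^2}{2g'^2}+\frac\lambda2(|\Phi|^2-\varphi_0^2)^2 .$$
Put $\bar g^2=g^2+g'^2$, $\tan\theta=g'/g$ and $e=g\sin\theta$. The masses are
$$M_W^2=\tfrac12g^2\varphi_0^2,\qquad M_Z^2=\tfrac12\bar g^2\varphi_0^2,\qquad M_H^2=2\lambda\varphi_0^2 .$$
We assume $M_H>M_Z$, as in nature. The mean field $b=\langle Y\rangle$ is $e$ times the mean magnetic field. Put $b_*=M_W^2$ and $y=Y-b_*$.

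**Ginzburg–Landau (GL).** The bundle has rank one, $D=\nabla-iA$, and
$$\mathcal E=|D\psi|^2+(\operatorname{curl}A)^2+\frac{\kappa^2}2(|\psi|^2-\varphi_0^2)^2,\qquad \kappa^2>\tfrac12 .$$
Put $b=\langle\operatorname{curl}A\rangle$, $b_*=\kappa^2\varphi_0^2$ and $y=b_*-\operatorname{curl}A$.

In both models the homogeneous state becomes unstable when $\langle y\rangle$ becomes positive. For small $\epsilon>0$ there is a hexagonal vortex-lattice solution $P_\epsilon$ with $\langle y\rangle=\epsilon$ and one flux quantum per cell (Proposition 3.2). Let $E_\triangle(\epsilon)$ be its mean energy. A *copy* of $P_\epsilon$ is its image under an orientation-preserving rigid motion and a gauge transformation.

**Theorem 1.** *In either model, fix the coupling constants. There is $\epsilon_0>0$ such that, for every $0<\epsilon<\epsilon_0$, every flat torus and every configuration on it,*
$$\langle\mathcal E\rangle\ \ge\ E_\triangle(\epsilon)+E_\triangle'(\epsilon)\,\big(\langle y\rangle-\epsilon\big).\tag{1.1}$$
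*Equality holds if and only if the configuration is a copy of $P_\epsilon$.*

Taking $\langle y\rangle=\epsilon$ shows that $P_\epsilon$ minimizes the energy at fixed mean field. The full inequality says that it also minimizes the Gibbs energy at fixed applied field.

**Corollary 2.** *Let $0<\epsilon<\epsilon_0$, and extend $P_\epsilon$ to $\mathbb R^3$ independently of $x_3$. No smooth compactly supported perturbation lowers its three-dimensional energy. In particular, its Hessian is nonnegative.*

*Proof.* Discard the nonnegative terms involving the third direction. Each horizontal slice is a compactly supported perturbation of $P_\epsilon$. It therefore defines a configuration with the same flux on a large torus compatible with $P_\epsilon$. Apply (1.1) and integrate in $x_3$. ∎

The constant $\epsilon_0$ comes from a compactness argument and is not explicit. Nothing is claimed far from $b_*$.

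### 1.2 Previous results

Ambjørn and Olesen [AO] predicted the electroweak vortex lattice. MacDowell and Törnkvist [MT] found numerically that the hexagonal shape is the best lattice near $b_*$. Spruck and Yang [SY] constructed periodic solutions at the self-dual coupling $M_H=M_Z$.

For $M_H>M_Z$, the best previous result is that of Gardner and Sigal [GS]. They construct lattices with one flux quantum per cell and show that these have lower energy than the homogeneous state. Using the numerics of [MT], they conclude that the best such lattice tends to the hexagonal one as $b\to b_*$. They expect these solutions to be local minimizers, and list stability as their first open problem. Theorem 1 gives global minimality of the hexagonal solution.

For GL, the conjecture goes back to [A, KRA]. Existence, comparison among one-quantum lattices, and stability under classes of small perturbations are treated in [O, TS, ST]. Asymptotic reductions to a lowest Landau level problem and to a Coulomb energy are proved in [AS, SS].

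These limiting problems were solved in 2026. OpenAI [OA1, OA2] proved the universal optimality of the triangular lattice. Di Fratta and Slastikov [DS] and Cheng [C] deduced the sharp bound for the Abrikosov ratio in the lowest Landau level, and Cheng classified the equality cases on tori.

Such results determine the leading coefficient of the energy, but not the minimizers at any fixed $\epsilon>0$. The Hessian gap of the limiting problem closes like the fourth power of the smallest wave number [C], so ordinary perturbation theory gives an interval of fields that shrinks as the torus grows. To my knowledge, Theorem 1 is the first exact crystallization theorem for either field theory.

### 1.3 The external input

Let $\omega=e^{i\pi/3}$, $\ell^2=2/\sqrt3$ and $\Lambda=\ell\,\mathbb Z[\omega]$. This lattice has covolume one, and its dual is $\Lambda^*=i\Lambda$. Write $\hat f(k)=\int f(x)e^{-2\pi ik\cdot x}dx$ and $G_\alpha(k)=e^{-\pi\alpha|k|^2}$.

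**(C1)** *For every $\alpha\ge1$ there is a real radial Schwartz function $f_\alpha$ such that $G_\alpha-f_\alpha$ and $\hat f_\alpha$ are nonnegative and vanish on $\Lambda^*\setminus\{0\}$.*

**(C2)** *One can choose $f_1$ so that, for some $c>0$,*
$$G_1(k)-f_1(k)\ge c\,G_1(k)\operatorname{dist}\big(|k|^2/\ell^2,\{1,2,3,\dots\}\big)^2 .$$

Statement (C1) is the main construction of [OA1, OA2]. **The WS theorem uses only (C1).**

The GL theorem also uses (C2), which rests on the strict sign estimates inside the construction of [OA2]. Cheng lists those estimates in [C, Hypothesis 4.2] and derives from them an inequality stronger than (C2) in [C, Proposition 4.3].

### 1.4 Outline

Let $\delta$ be the root-mean-square local distance of a solution from the copies of $P_\epsilon$. The main step (Section 5) shows that the average of every local observable differs from its lattice value by $O(\delta^2)$, uniformly in the torus. All corrections to the lowest Landau level energy are then $O(\epsilon\delta^2)$.

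We divide the change in the pair correlation by $\delta^2$ and let $\epsilon\to0$. This produces a self-dual tempered distribution, to which the linear programming argument of Cohn and Kumar [CK] applies. Two rigidity lemmas on the whole plane (Section 4) then force $\delta=0$ for minimizers.

The use of self-duality with (C1) follows [DS, C]. Balancing errors against a sum of local squared distances is in the spirit of Theil [T].

## 2. The field equations

For a vector or an operator, write $V_\pm=V_1\pm iV_2$. Both models are scale covariant: a dilation only changes $\varphi_0$. We normalize $b_*=2\pi$, except when we dilate by a factor $1+O(\epsilon)$ to make $b=2\pi$. Constants never depend on the torus.

### 2.1 Bogomolny identities

Use $\langle|\mathcal D\Phi|^2\rangle=\langle|\mathcal D_+\Phi|^2+\Phi^*i[\mathcal D_1,\mathcal D_2]\Phi\rangle$ and complete squares. This shows that $\langle\mathcal E\rangle-\langle Q\rangle$ is an affine function of $b$, where $Q$ is defined as follows.

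In GL, with $H=\operatorname{curl}A+\frac12|\psi|^2$,
$$Q=|D_+\psi|^2+(H-b_*)^2+\tfrac12(\kappa^2-\tfrac12)|\psi|^4 .$$
In WS, with $\varrho=|\Phi|^2-\varphi_0^2$,
$$Q=|\mathcal D_+\Phi|^2+\frac{|\vec F+\frac{g^2}2\Phi^*\vec\tau\Phi|^2}{2g^2}+\frac{(y+\frac{g'^2}2\varrho)^2}{2g'^2}+\frac{4\lambda-\bar g^2}8\varrho^2 .$$
All coefficients are positive. Hence, for real $\mu$,
$$y^2\le CQ,\qquad \tfrac12Q-C\mu^2\le Q-\mu y\le2Q+C\mu^2 .\tag{2.1}$$

Call a configuration *uncondensed* if $\psi=0$ (GL), or if $|\Phi|=\varphi_0$ and $\mathcal D\Phi=0$ (WS). Then $Q=c_0y^2$, where $c_0=1$ in GL and $c_0=1/(2e^2)$ in WS.

### 2.2 A first-order system

The GL equations are
$$D_-D_+\psi=\big(H-b_*+(\kappa^2-\tfrac12)|\psi|^2\big)\psi,\qquad \partial_+H=\bar\psi D_+\psi .$$

In WS, wherever $\Phi\ne0$, use the unitary gauge
$$\Phi=(0,\varphi),\quad \varphi>0,\qquad \mathcal D=\nabla-i\begin{pmatrix}A+Z&W\\ \bar W&Z\end{pmatrix},\qquad D=\nabla-iA .$$
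Define
$$\sigma=\tfrac12(|W_-|^2-|W_+|^2),\qquad \mathcal F=D_+W_--D_-W_+,$$
$$N=\operatorname{curl}Z+\sigma,\qquad H=\sin^2\!\theta\,F^3+\cos^2\!\theta\,Y .$$
Then $F^3=\operatorname{curl}A-2\sigma=H-2\cos^2\!\theta\,N$ and $Y=H+2\sin^2\!\theta\,N$. Also
$$|\vec F|^2=(F^3)^2+|\mathcal F|^2,\qquad \mathcal D_+\Phi=(-iW_+\varphi,\ \partial_+\varphi-iZ_+\varphi),$$
and
$$\mathcal E=\frac{H^2}{2e^2}+\frac{2N^2}{\bar g^2}+\frac{|\mathcal F|^2}{2g^2}+|\nabla\varphi|^2+\varphi^2\big(|Z|^2+\sigma+|W_+|^2\big)+\frac\lambda2(\varphi^2-\varphi_0^2)^2 .\tag{2.2}$$
With $S=4(\nabla\log\varphi-iZ)\cdot W$, the Euler–Lagrange equations give
$$\begin{gathered}
2D_+W_-=\mathcal F-S,\qquad 2D_-W_+=-\mathcal F-S,\qquad D_-\mathcal F=(g^2\varphi^2-2F^3)W_-,\\
\partial_-H=\sin^2\!\theta\,(\bar{\mathcal F}W_-+\mathcal F\,\overline{W_+}),\qquad \partial_+Y=-ig'^2\varphi^2Z_+,\\
\partial_-Z_+=i(N-\sigma)-2Z\cdot\nabla\log\varphi,\qquad \Delta\varphi=\big(|Z|^2+|W|^2+\lambda(\varphi^2-\varphi_0^2)\big)\varphi .
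\end{gathered}\tag{2.3}$$
Here we used $(D-2iZ)\cdot(\varphi^2W)=0$ and $\operatorname{div}(\varphi^2Z)=0$. Both are components of the Higgs equation.

### 2.3 Rescaling

Let $t>0$ be small. In GL set
$$\psi=t^{1/2}u,\qquad D_+\psi=t^{3/2}\eta,\qquad H=b_*-th,\qquad \Psi=(u,\eta;h).$$
In WS set
$$W_-=(2t)^{1/2}u,\qquad (\mathcal F,W_+)=(2t)^{3/2}(\eta,v),\qquad (H-b_*,N,Z,\varphi-\varphi_0)=t(h,n,\zeta,\phi),$$
and $\Psi=(u,\eta,v;h,n,\zeta_+,\phi,\partial_+\phi)$. The components before the semicolon are *charged*, and the others are gauge invariant.

Put $\rho=|u|^2$ and $\beta=y/t$. Thus $\beta=h+\rho/2$ in GL and $\beta=h+2\sin^2\!\theta\,n$ in WS. Define
$$\mathcal V=(\kappa^2-\tfrac12)\rho\quad\text{(GL)},\qquad \mathcal V=2\cos^2\!\theta\,n+g^2\varphi_0\phi\quad\text{(WS)}.$$

Let $\mathcal R$ denote any gauge-covariant function of $(\Psi,t)$ that is smooth up to $t=0$. Both models give
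$$D_+u=t\mathcal R,\qquad D_-\eta=(\mathcal V-h)u+t\mathcal R,\qquad \nabla h=t\mathcal R,\qquad \operatorname{curl}A=2\pi+t\mathcal R .\tag{2.4a}$$
In WS we also have
$$\begin{gathered}
2D_-v=-\eta-(\varphi_0^{-1}\partial_+\phi-i\zeta_+)u+t\mathcal R,\qquad \Delta\phi=M_H^2\phi+\varphi_0\rho+t\mathcal R,\\
\partial_+n=-iM_Z^2\zeta_++t\mathcal R,\qquad \partial_-\zeta_+=i(n-\rho)+t\mathcal R .
\end{gathered}\tag{2.4b}$$
In a Coulomb gauge, (2.4) is a first-order elliptic system for $(\Psi,A)$, and it is regular at $t=0$.

For a solution on a torus and any constant $h_0$,
$$\langle\mathcal E\rangle=\mathrm{const}+t^2\big\langle c_0(h-h_0)^2+c_1(\mathcal V-2h_0)\rho+t\mathcal R\big\rangle .\tag{2.5}$$
Here $c_1=\frac12$ in GL and $c_1=g^{-2}$ in WS. The constant depends on the solution only through $b$.

In GL, (2.5) follows by subtracting $2h_0\beta$ from $Q/t^2$. In WS, subtract $e^{-2}(b_*+th_0)(H+2\sin^2\!\theta\,\sigma)$ from (2.2); the last factor has mean $b$. Then use the following consequences of (2.4b):
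$$\langle n^2+M_Z^2|\zeta|^2\rangle=\langle n\rho+t\mathcal R\rangle,\qquad \langle|\nabla\phi|^2+M_H^2\phi^2\rangle=\langle-\varphi_0\phi\rho+t\mathcal R\rangle .$$

### 2.4 The limit system

At $t=0$ we may take $A=\pi(-x_2,x_1)$. Then $D_+=2\bar\partial+\pi x$ and $D_-=2\partial-\pi\bar x$. These operators commute with the magnetic translations
$$(T_au)(x)=e^{i\pi a\times x}u(x-a),\qquad a\times x=\operatorname{Im}(\bar ax),\qquad T_aT_{a'}=e^{i\pi a\times a'}T_{a+a'} .$$

Let $\mathcal L$ be the space of polynomially bounded solutions of $D_+u=0$. Its elements have the form $u=f(x)e^{-\pi|x|^2/2}$ with $f$ entire. If $u\neq0$, then
$$\Delta\log\rho=4\pi\Big(\sum_{u(z)=0}\delta_z-1\Big).\tag{2.6}$$
Let $u_\triangle\in\mathcal L$ correspond to the Weierstrass sigma function of $\Lambda$, normalized by $\langle\rho_\triangle\rangle=1$. Classically, $T_au_\triangle=\pm u_\triangle$ for $a\in\Lambda$, and the Fourier coefficient of $\rho_\triangle$ at $\nu\in\Lambda^*$ has modulus $e^{-\pi|\nu|^2/2}$.

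For a polynomially bounded solution of the limit system, $h$ is constant and $\mathcal V=K\rho$, where
$$K=\kappa^2-\tfrac12\quad\text{(GL)},\qquad K=2b_*\big[(-\Delta+M_Z^2)^{-1}-(-\Delta+M_H^2)^{-1}\big]\quad\text{(WS)}.$$
In WS we can write $K=2b_*\int_0^\infty e^{s\Delta}(e^{-M_Z^2s}-e^{-M_H^2s})\,ds$, so $K$ has a positive, continuous, exponentially decaying kernel. Let $V$ be the product of $G_1$ and the symbol of $K$. Then
$$V=(\kappa^2-\tfrac12)G_1\quad\text{(GL)},\qquad V=\int_1^\infty G_\alpha\,w(\alpha)\,d\alpha\quad\text{(WS)},\tag{2.7}$$
where $w$ is positive on $(1,\infty)$ and decays exponentially.

**Lemma 2.1.** *Suppose $\eta$ and $D_-\eta$ are polynomially bounded. Then*
$$|\eta|\le\frac{e^{-\pi|x|^2/2}}{2\pi|x|}*|D_-\eta| ,\tag{2.8}$$
*and $D_-\eta\in\mathcal L$ implies $\eta=0$.*

*Consequently, a bounded solution of the limit system with $u\ne0$ is determined by $\rho$ up to gauge. A polynomially bounded solution of the system linearized at such a solution is determined by $\dot\rho$ up to gauge. If $\dot\rho=q\rho$ with $q$ constant, then $\dot\beta=q\beta$.*

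*Proof.* We have $2\partial(\eta e^{-\pi|x|^2/2})=e^{-\pi|x|^2/2}D_-\eta$. The Cauchy–Pompeiu formula gives (2.8) at the origin, and magnetic translation gives it everywhere.

The function $D_-\eta$ is orthogonal to every $x^le^{-\pi|x|^2/2}$. If it lies in $\mathcal L$, it therefore vanishes, and so does $\eta$.

Now $\rho$ determines $u$ up to a constant phase, and it determines $n,\zeta,\phi$ through (2.4b). The first part of the lemma then determines $h$, $\eta$ and $v$. The same argument applies to a linearized solution, after gauging away $\dot A$, whose curl is zero.

The last claim follows from a symmetry of the limit system: multiply $u$ by $s$, the neutral fields by $s^2$, and $\eta,v$ by $s^3$. ∎

## 3. Uniform estimates and a reduction

Put $m(x)=\big(\int_{B_1(x)}Q\big)^{1/2}$.

**Lemma 3.1.** *There is $m_0>0$ with the following property. If a solution has $m=m(x)\le m_0$, then on $B_{1/2}(x)$ the field $\Phi$ does not vanish, and*
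$$\psi,\ W_-=O(m^{1/2}),\qquad D_+\psi,\ \mathcal F,\ W_+,\ H-b_*,\ N,\ Z,\ \varphi-\varphi_0=O(m),$$
*together with all covariant derivatives.*

*If a solution on a torus has $\sup m\le C_0t$ with $t$ small, then $\Psi$ and each of its covariant derivatives are bounded in terms of $C_0$.*

*Proof.* The bound on $Q$ controls the curvature and $\mathcal D_+\Phi$ in $L^2$, and $\Phi$ in $L^4$. In local Coulomb gauges [U] the equations are elliptic and subcritical. Hence these solutions form a precompact family in $C^\infty_{\rm loc}(B_1(x))$ modulo gauge.

Consider WS. If $Q=0$, then $\varphi=\varphi_0$ and $W_+=Z=N=0$. Hence $\sigma=0$ and $W=0$. By compactness, when $m_0$ is small the unitary gauge exists on a slightly smaller disc, and all fields there are bounded in every $C^l$. We shrink the disc a little at each of the following steps.

The formula for $Q$ bounds
$$\varphi-\varphi_0,\quad H-b_*,\quad N,\quad \mathcal F,\quad W_+,\quad \partial_+\varphi-iZ_+\varphi$$
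by $Cm$ in $L^2$. Therefore $Z=O(m)$ in $H^{-1}$, and $\sigma=N-\operatorname{curl}Z=O(m)$ in $H^{-2}$. Testing $\sigma$ against a cutoff function gives $\|W_-\|_{L^2}^2\le Cm$.

Now regard (2.3) as a linear system with smooth bounded coefficients, and apply interior estimates three times:

1. The charged equations are homogeneous, so all charged fields are $O(m^{1/2})$.
2. The neutral equations then have sources $O(m)$, so the neutral fields are $O(m)$.
3. The equations for $(\mathcal F,W_+)$ then have sources $O(m^{3/2})$, so these two fields are $O(m)$.

In GL the bound $\|\psi\|_{L^4}^2\le Cm$ is immediate, and the same three steps apply.

For the last assertion, only $\eta$ and $v$ remain to be bounded. By the equations, $D_-\eta$ is bounded with all derivatives. Since $-D_+D_-=-D^2+\operatorname{curl}A$ and $\operatorname{curl}A\ge\pi$, the maximum principle gives $\pi\|\eta\|_\infty\le\|D_+D_-\eta\|_\infty$. Interior estimates bound the derivatives. The same argument then applies to $v$. ∎

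Let $\Gamma$ be the group generated by $x\mapsto\omega x$ and $x\mapsto x+\ell$. The next proposition concerns the hexagonal solution of [GS, O, TS]. We include its construction because we need its symmetry and the convexity of its energy.

**Proposition 3.2.** *For small $\epsilon>0$ there is a solution $P_\epsilon$ with $\langle y\rangle=\epsilon$ which, after dilation to $b=2\pi$, is $\Gamma$-invariant up to gauge. The function $Q_\triangle(\epsilon)=\langle Q\rangle_{P_\epsilon}$ is analytic at $0$, and*
$$Q_\triangle(\epsilon)=c_\triangle\epsilon^2+O(\epsilon^3),\qquad 0<c_\triangle<c_0 .$$
*Rescale with $t=\epsilon$. Every sequence $\epsilon\to0$ has a subsequence along which $P_\epsilon$ converges smoothly, modulo gauge, to a solution $P_0$ of the limit system with $u_0=\sqrt r\,u_\triangle$ and $r>0$.*

*Proof.* Fix $b=2\pi$ and vary $b_*$. Let $\Gamma$ act by magnetic translations and rotations, combined with constant gauge transformations chosen so that the mode $\psi=u_\triangle$, respectively $W_-=u_\triangle$, is fixed.

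Restrict $\langle Q\rangle$ to invariant $H^1$ configurations in the Coulomb slice through the homogeneous solution. Small critical points of this restriction are solutions, by gauge invariance and symmetric criticality.

The Hessian on the slice is Fredholm. At $\epsilon=0$ its kernel is found by linearizing the squares in $Q$. It consists of the complex multiples $su_\triangle$ of the mode above. Constant one-forms are excluded by rotation invariance.

Lyapunov–Schmidt reduction and phase invariance give an analytic function of $(\epsilon,|s|^2)$:
$$c_0\epsilon^2-c_2\epsilon|s|^2+c_3|s|^4+O\big((|\epsilon|+|s|^2)^3\big).$$
Here $c_2>0$, because the quadratic energy of the mode is $-\epsilon\langle|\psi|^2\rangle$, respectively $-\epsilon g^{-2}\langle|W_-|^2\rangle$.

By (2.1), the reduced function is at least $c\epsilon^2$. This forces $c_3>0$ and $c_\triangle:=c_0-c_2^2/(4c_3)>0$. The implicit function theorem gives a critical point with $|s|^2=c_2\epsilon/(2c_3)+O(\epsilon^2)$. Undoing the dilation does not change the leading term of the energy.

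Lemma 3.1 gives subsequential limits. If $u_0=0$, then $h=1$ and $Q_\triangle/\epsilon^2\to c_0$, a contradiction. By (2.6), $u_0$ has exactly one zero per cell. Its zero set is $\Gamma$-invariant, so it equals $\Lambda$. Hence $u_0$ is a multiple of $u_\triangle$. ∎

**Proposition 3.3.** *Let $\mu>0$ be small, and let $T$ have injectivity radius at least $L=\mu^{-1/2}$. Every minimizer of $\int_T(Q-\mu y)$ over all bundles and configurations satisfies $\sup m\le C\mu$.*

Minimizers exist by (2.1) and Uhlenbeck compactness [U]. They are smooth solutions in suitable gauges.

*Proof.* **Step 1: surgery.** Let $X\subset T$ be a nonempty finite set such that every point with $m>m_0$ lies within distance $2$ of $X$. Put
$$\Omega_R=\{\operatorname{dist}(\cdot,X)<R\},\qquad \mathcal Q(R)=\int_{\Omega_R}Q .$$
For $R\ge L$, choose a cutoff $\chi$ with $\chi=0$ on $\Omega_{R+1}$, $\chi=1$ outside $\Omega_{R+L-1}$, and $|\nabla\chi|\le C/L$.

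In GL, replace $\psi$ by $\chi\psi$. In WS, keep the connection $A+2Z$ on the determinant line bundle, which is defined everywhere, and multiply $W$, $Z$ and $\varphi-\varphi_0$ by $\chi$. This defines a configuration on the sum of the determinant bundle and a trivial line bundle.

By Lemma 3.1, in the transition layer the new density satisfies
$$Q^{\rm new}\le C(m^2+L^{-2}m)\le C(m^2+\mu^2).$$
On $\Omega_{R+1}$ the new configuration is uncondensed, so $Q^{\rm new}=c_0y^2\le CQ$ there.

Next, change the line bundle and its connection inside $\Omega_R$. We may add to its curvature any function in $C_c^\infty(\Omega_R)$ whose integral over each component lies in $2\pi\mathbb Z$. Each component has area at least $\pi L^2=\pi/\mu$. We can therefore arrange that $\int_{\Omega_R}Q^{\rm new}\le C\mu^2|\Omega_R|$.

Minimality and (2.1) now give
$$\mathcal Q(R)\le C\big(\mathcal Q(R+L)-\mathcal Q(R)\big)+C\mu^2|X|(R+L)^2 .$$
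Thus $\mathcal Q(R)\le\vartheta\mathcal Q(R+L)+\mu^2|X|(R+L)^2$ with a fixed $\vartheta<1$. Since $\mathcal Q$ is bounded, iteration yields
$$\mathcal Q(L)\le C\mu|X| .$$

Suppose $\{m>m_0\}$ is nonempty, and take for $X$ a maximal $2$-separated subset of it. Then $m_0^2|X|\le C\mu|X|$, which is false for small $\mu$. So this set is empty, and we may take $X=\{x\}$. We obtain
$$\int_{B_L(x)}Q\le C\mu\qquad\text{for all }x.\tag{3.1}$$

**Step 2: blow-up.** Let $t=\sup m$, so that $t\le C/L$ by (3.1). Suppose that $t/\mu\to\infty$ along a sequence with $\mu\to0$. Rescale with this $t$. By Lemma 3.1, $\Psi$ is bounded with all derivatives.

By (2.4a) and (3.1),
$$|\nabla h|\le C/L,\qquad \int_{B_L(x)}h^2\le C\mu/t^2=o(L^2).$$
Hence $h\to0$ uniformly.

Centre at a maximum point of $m$ and pass to the limit. We obtain a bounded solution of the limit system with $h=0$. It is nonzero, because $Q/t^2\le C|\Psi|^2$. It follows that $u\ne0$, and $D_-\eta=(K\rho)u$.

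The submean inequality $\rho(x)\le C\int_{B_1(x)}\rho$ gives $K\rho\ge c\rho$. Multiply the equation by $\chi\bar u$, where now $\chi=e^{-s\sqrt{1+|x|^2}}$ with $s$ small, and integrate by parts:
$$c\int\chi|u|^4\le\int\chi\,\rho K\rho\le s\int\chi|u||\eta|\le Cs\int\chi|u|^4 .$$
The last step uses Hölder's inequality, (2.8), and Young's inequality with the slowly varying weight $\chi$. Its constant is uniform for small $s$. Taking $s$ small gives $u=0$, a contradiction. ∎

The rest of the paper proves the following statement.

**Proposition 3.4.** *For each $C_0$ there is $\epsilon_1>0$ with the following property. If a solution on a torus satisfies*
$$\langle y\rangle=\epsilon\in(0,\epsilon_1),\qquad \sup m\le C_0\epsilon,\qquad \langle\mathcal E\rangle\le E_\triangle(\epsilon),$$
*then it is a copy of $P_\epsilon$.*

*Proof of Theorem 1, assuming Proposition 3.4.* Put $\mu=Q_\triangle'(\epsilon)$, which is comparable to $\epsilon$. Inequality (1.1) is equivalent to $\langle Q-\mu y\rangle\ge Q_\triangle(\epsilon)-\mu\epsilon$.

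Suppose a configuration has $\langle Q-\mu y\rangle\le Q_\triangle(\epsilon)-\mu\epsilon$. Lift it to a finite cover to which Proposition 3.3 applies. Let $U$ be any minimizer on that cover, and put $\epsilon'=\langle y\rangle_U$. Then
$$c\epsilon'^2-\mu\epsilon'\le\langle Q-\mu y\rangle_U\le-c\mu^2 ,$$
so $\epsilon'$ is comparable to $\mu$. Hence $\sup m\le C\epsilon'$. By convexity of $Q_\triangle$,
$$\langle Q\rangle_U\le Q_\triangle(\epsilon)+\mu(\epsilon'-\epsilon)\le Q_\triangle(\epsilon').$$
Proposition 3.4 shows that $U$ is a copy of $P_{\epsilon'}$. Both inequalities are therefore equalities, and strict convexity gives $\epsilon'=\epsilon$.

So the minimum equals $Q_\triangle(\epsilon)-\mu\epsilon$. The original configuration is thus itself a minimizer, and hence a copy of $P_\epsilon$. Conversely, copies of $P_\epsilon$ give equality. ∎

## 4. Self-duality and rigidity in the lowest Landau level

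The first lemma is a form of the self-duality of the guiding-centre structure factor (compare [G, H]). It does not require positivity, which matters because we will apply it to a difference of two correlation functions.

**Lemma 4.1.** *Let $\Xi(z,w)$ be polynomially bounded and even in each variable. Suppose that $e^{\pi(|z|^2+|w|^2)/4}\,\Xi$ is holomorphic in $(z,\bar w)$. Then the Fourier transform of $z\mapsto\Xi(z,z)$ equals $G_1\Sigma$, where $\Sigma$ is a tempered distribution with*
$$\hat\Sigma(k)=\Sigma(ik).$$
*The bounds on $\Sigma$ depend only on the polynomial bound on $\Xi$.*

*Proof.* Put $e_l(z)=(\pi/2)^{l/2}(l!)^{-1/2}z^le^{-\pi|z|^2/4}$. Expand
$$\Xi(z,w)=\sum_{l,l'\ \rm even}c_{ll'}\,e_l(z)\overline{e_{l'}(w)} .$$
Cauchy's estimate on the circles $\pi|z|^2=2l$, $\pi|w|^2=2l'$, together with Stirling's formula, shows that $c_{ll'}$ grows at most polynomially.

The Fourier transform of $e_l\overline{e_{l'}}$ is $G_1h_{ll'}$, where
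$$h_{ll'}=\frac{2\,i^{l+l'}}{\sqrt{(2\pi)^{l+l'}\,l!\,l'!}}\;e^{\pi|k|^2}\,\bar\partial^{\,l}\partial^{\,l'}e^{-2\pi|k|^2}.$$
These are the complex Hermite functions, with $L^2$ norm $\sqrt2$. Hence $\Sigma=\sum c_{ll'}h_{ll'}$ converges in $\mathcal S'$. To justify the termwise transform, insert factors $s^{l+l'}$ and let $s\uparrow1$.

Finally, $\hat h_{ll'}=(-i)^{l+l'}h_{ll'}$ and $h_{ll'}(ik)=i^{l-l'}h_{ll'}(k)$. The two factors agree when $l$ and $l'$ are even. ∎

Define the radial Schwartz function
$$p(k)=G_1(k)\,\frac{\sin(\pi|k|^2/\ell^2)}{\pi|k|^2/\ell^2}.$$
It equals $1$ at the origin and vanishes on $\Lambda^*\setminus\{0\}$. Thus $\check p*\rho_\triangle=1$, where $\check p$ is the inverse Fourier transform.

The next lemma is a converse. Cheng [C] proved the corresponding statement on tori using finite Weyl systems. We need it without any periodicity assumption.

**Lemma 4.2.** *Let $u\in\mathcal L$ be bounded, and suppose that $\check p*\rho$ is a constant $r>0$. Then $\rho$ is a rigid motion of $r\rho_\triangle$.*

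*Proof.* The hypothesis gives $e^{2\pi i|k|^2/\ell^2}\hat\rho=\hat\rho$. In particular, $|k|^2\in\ell^2\mathbb Z$ on $\operatorname{supp}\hat\rho$.

For each $x$, apply Lemma 4.1 to $u_x(z)\overline{u_x(w)}$, where $u_x(z)=u(x+z/2)u(x-z/2)$. The bounds are uniform in $x$. Taking the Fourier transform in $x$ as well, we find that
$$\Pi(q,k)=e^{\pi|k|^2}\,\hat\rho(q/2+k)\,\hat\rho(q/2-k)$$
is tempered, and that its partial Fourier transform in $k$ is $\Pi(q,ik)$. The product here is a tensor product, written in new coordinates.

Since $|q/2+k|^2-|q/2-k|^2=2q\cdot k$ and $2/\ell^2=\sqrt3$, we have $e^{2\pi i\sqrt3\,q\cdot k}\,\Pi=\Pi$. Taking the partial Fourier transform gives
$$\Pi(q,k\pm i\sqrt3\,q)=\Pi(q,k).$$
Therefore
$$k',k''\in\operatorname{supp}\hat\rho\quad\Longrightarrow\quad k'\pm i\sqrt3\,(k'+k'')\in\operatorname{supp}\hat\rho .$$

Write $k'\overline{k''}=\ell^2(s_1+is_2)$. The squared lengths of the two new points lie in $\ell^2\mathbb Z$. This says that $a_\pm=6s_1\pm2\sqrt3\,s_2$ are integers. Hence
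$$6(s_1+is_2)=a_+\omega+a_-\bar\omega\in\mathbb Z[\omega].$$
The norm of this element is $36|k'|^2|k''|^2/\ell^4$, which is divisible by $36$. In $\mathbb Z[\omega]$ the prime $2$ is inert and $3$ is ramified, so the element itself is divisible by $6$. We have proved that
$$k'\overline{k''}\in\ell^2\,\mathbb Z[\omega]\qquad\text{for all }k',k''\in\operatorname{supp}\hat\rho .$$

Consequently, every nonzero element of the $\mathbb Z[\omega]$-module generated by the support has length at least $\ell$. The support therefore lies in a lattice $k_0\mathbb Z[\omega]$ with $|k_0|\ge\ell$.

Since $\rho$ is bounded, it is periodic under the dual lattice, which is triangular with covolume at most one. By (2.6), this covolume equals the number of zeros per cell. So it is exactly one.

After a rigid motion, $\log(\rho/\rho_\triangle)$ is harmonic and periodic, hence constant. The hypothesis fixes the constant. ∎

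Let $\mathcal T$ be the three-dimensional space of infinitesimal rigid motions of $\rho_\triangle$. For $\dot u\in\mathcal L$, write $\dot\rho=2\operatorname{Re}(\bar u_\triangle\dot u)$.

**Lemma 4.3.** *If $\check p*\dot\rho=0$, then $\dot\rho\in\mathcal T$.*

*Proof.* Let $X$ be $e^{\pi|k|^2/2}$ times the Fourier transform of $\bar u_\triangle\dot u$, and put $X^*(k)=\overline{X(-k)}$. The hypothesis reads $p\,(X+X^*)=0$.

For square-integrable $u_1,u_2\in\mathcal L$, the reproducing formula gives
$$e^{\pi|k|^2/2}\,\widehat{\bar u_1u_2}(k)=\int\bar u_1\,T_{ik}u_2 .$$
Replacing $u_1$ by $T_{-i\nu}u_1$ therefore shifts the argument of the left side by $\nu$ and multiplies it by $e^{i\pi\nu\times k}$. This covariance extends to all of $\mathcal L$, by approximating each entire factor $f(x)$ by $f(sx)$ with $s\uparrow1$.

Hence, for $\nu\in\Lambda^*$, with the same sign in both formulas,
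$$X(k+\nu)=\pm e^{-i\pi\nu\times k}X(k),\qquad X^*(k+\nu)=\pm e^{i\pi\nu\times k}X^*(k).$$
On the open disc $B_\ell$ we have $p\ne0$, so $X^*=-X$ there. Therefore
$$p(k+\nu)\,\sin(\pi\nu\times k)\,X(k)=0\quad\text{on }B_\ell,\qquad \nu\in\Lambda^* .\tag{4.1}$$

Let $k\notin\Lambda^*$. After a lattice translation, $k$ lies in a closed elementary triangle with vertices $0,-\nu_1,-\nu_2$. Its distance to each vertex is less than $\ell$. Moreover, $\nu_1\times k$ and $\nu_2\times k$ are not both integers. So (4.1) shows that $X$ vanishes near $k$. Thus $X$ is supported on $\Lambda^*$, and $\dot u$ is determined by the part $X_0$ of $X$ at the origin.

For $|\nu|=\ell$, the zero of $p$ at $\nu$ is simple. Hence (4.1) gives
$$(2k\cdot\nu+|k|^2)(\nu\times k)\,X_0=0 .$$
Adding the equations for $\nu$ and $-\nu$ gives $\operatorname{Im}(\bar\nu^2k^2)X_0=0$. Using two different directions $\nu$, we get $k^2X_0=\bar k^2X_0=0$.

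So $X_0$ lies in the complex span of $\delta_0,\partial\delta_0,\bar\partial\delta_0,\partial\bar\partial\delta_0$. The condition $X_0^*=-X_0$ leaves four real dimensions. The phase rotation, the two magnetic translations and the spatial rotation of $u_\triangle$ already provide four independent solutions. ∎

A variation $\dot\rho$ moves the zero $a\in\Lambda$ with a velocity $\mathsf v(a)$, defined by $\nabla\dot\rho(a)=-\nabla^2\rho_\triangle(a)\,\mathsf v(a)$.

**Lemma 4.4.** *Suppose that $\dot\rho\circ\gamma-\dot\rho\in\mathcal T$ for all $\gamma\in\Gamma$, that $\mathsf v(0)=0$, and that $\mathsf v(\ell)\in\mathbb R$. Then $\dot\rho=q\rho_\triangle$ for a constant $q$.*

*Proof.* Elements of $\mathcal T$ do not change the lengths of lattice edges, and $\Gamma$ acts transitively on these edges. So $\mathsf v$ stretches all edges at the same rate.

After subtracting a dilation, each triangle moves rigidly, and adjacent triangles move by the same motion. The normalization then gives $\mathsf v(a)=ca$ with $c$ real.

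It follows that $q=(\dot\rho+c\,x\cdot\nabla\rho_\triangle)/\rho_\triangle$ is locally bounded. Away from $\Lambda$, the quotient $\dot\rho/\rho_\triangle$ is harmonic, so (2.6) gives $\Delta q=-8\pi c$. The singularities of $q$ are removable.

For $a\in\Lambda$, the function $(q(\cdot+a)-q)\rho_\triangle$ lies in $\mathcal T$ and moves no zero. Hence it vanishes. So $q$ is periodic, which forces $c=0$ and $q$ constant. ∎

## 5. Averages agree with the lattice to second order

Suppose that Proposition 3.4 fails. Then there are solutions $U=U_j$, with $\epsilon_j\to0$, which satisfy its hypotheses but are not copies of $P=P_{\epsilon_j}$. We suppress the index $j$, take it large, and pass to subsequences freely.

Dilate so that $b=2\pi$, and rescale with $t=\langle y\rangle$. Then $U$ and $P$ solve the same system (2.4), their fields are bounded with all derivatives, and
$$\langle\beta\rangle_U=\langle\beta\rangle_P=1 .\tag{5.1}$$
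We may assume that $P\to P_0$. By this convergence and by symmetry, the zeros of $u_P$ are nondegenerate and form exactly the lattice $\Lambda$.

For $R\ge1$, the symbol $\operatorname{poly}(R)$ denotes a bound $CR^C$ with $C$ independent of $j$ and $R$.

### 5.1 Local distance from the lattice

The charged vector $J=(u,D_-u)$ is bounded away from zero for $P$. Let $\mathsf C$ be the vector consisting of the charged components of $\Psi$ together with $J$, $D_+J$ and $D_-J$. Define the gauge-invariant field
$$I_U=\big(\text{neutral components of }\Psi,\ \ \mathsf C\mathsf C^*\big).$$
Rigid motions $\gamma$ act linearly on such fields by tensor pullback. We have $I_{\gamma^*U}=\gamma^*I_U$, and $\gamma^*I_P=I_P$ for $\gamma\in\Gamma$. We use rotation-invariant $C^l$ norms.

Wherever $I_U$ is close to $I_P$, there is a unique *adapted gauge* in which $J_P^*J>0$. In that gauge
$$\mathsf C=\frac{(\mathsf CJ^*)J_P}{(J_P^*JJ^*J_P)^{1/2}},\qquad i(A-A_P)J=(\nabla-iA_P)J-DJ .\tag{5.2}$$
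Thus $U-P:=(\Psi-\Psi_P,A-A_P)$ is a smooth function of $I_U-I_P$ and its first derivatives. Conversely, $I_U-I_P$ is a polynomial in $U-P$ and its covariant derivatives of order at most two.

For every $l$,
$$\|I_U-I_P\|_{C^l(B_4(x))}\le C_l\,\|I_U-I_P\|_{C^1(B_5(x))}.\tag{5.3}$$
This is trivial unless the right side is small. In that case (5.2) bounds $U-P$ in $C^0$. A gauge transformation whose phase has comparable $W^{1,4}$ norm achieves $\operatorname{div}(A-A_P)=0$. The difference of the two solutions then satisfies a linear elliptic system with bounded smooth coefficients, and interior estimates give (5.3).

Define
$$d(x)=\min_\gamma\|I_U-\gamma^*I_P\|_{C^1(B_5(x))},\qquad \delta^2=\langle d^2\rangle,$$
and let $\gamma_x$ attain the minimum. The function $d$ is continuous and uniformly bounded.

**Lemma 5.1.** *For all $x$, $l$ and $R\ge1$,*
$$\|I_U-\gamma_x^*I_P\|_{C^l(B_R(x))}\le C_lR^2\big(d(x)+\|d\|_{L^2(B_{R+2}(x))}\big).$$
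*Moreover, $d(x)\le C\|d\|_{L^2(B_{10}(x))}$.*

*Proof.* The map $\gamma\mapsto\gamma^*I_P|_{B_2}$ embeds the compact manifold $\Gamma\backslash SE(2)$, uniformly in $j$. Indeed, the nondegenerate zeros in $B_2$ determine the position of the lattice. Hence, for any centre $x'$,
$$\|\gamma^*I_P-\gamma'^*I_P\|_{C^l(B_R(x'))}\le C_lR\,\|\gamma^*I_P-\gamma'^*I_P\|_{C^0(B_2(x'))}.$$

In each square of a unit grid, choose a point at which $d$ is at most its $L^2$ norm on that square. Join $x$ to any square meeting $B_R(x)$ by a chain of $O(R)$ such points, with steps shorter than $3$.

For consecutive points $x',x''$, the two best lattices differ on $B_2(x')$ by at most $d(x')+d(x'')$. Sum the displayed estimate along the chain, and use (5.3) at its end. This proves the first claim.

For the second claim, apply the first with $R=6$ at a minimum point of $d$ in $\overline{B_1(x)}$. ∎

If $\delta=0$, then Lemma 5.1 and (5.2) would make $U$ a copy of $P$. Hence $\delta>0$.

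### 5.2 The averaging estimate

An *observable of range $R$* is a smooth function $F$ of the values of $\Psi$, and of its covariant derivatives up to a fixed order, at a fixed number of points of $B_R$. Charged components are first parallel transported to the origin along segments, and $F$ must be invariant under their common phase.

Let $[F]_U$ be the average of $F(\gamma^*U)$ over all rigid motions modulo periods. For a scalar local density this equals $\langle F\rangle_U$.

**Proposition 5.2.** *For every observable of range $R$,*
$$\big|[F]_U-[F]_P\big|\le\operatorname{poly}(R)\,\delta^2 .$$
*The bound is uniform in the points, and uniform for functions $F$ bounded in $C^2_{\rm loc}$.*

The immediate bound is $O(\delta)$. To remove the linear term, we average the solution as seen from its own vortices.

*Proof.* Fix a small $d_0>0$. Call a zero $z$ of $u$ *good* if $d(z)<d_0$. The zeros in $B_4(z)$ are then nondegenerate and lie within $Cd(z)$ of a rigid copy of $\Lambda$. In particular, $z$ has six neighbours.

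An *edge* is a pair $\mathsf e=(z,z')$, where $z$ is good and $z'$ is a neighbour of $z$. Let $\gamma_{\mathsf e}$ be the rigid motion taking $0$ to $z$ and the positive real axis to the ray through $z'$. Set
$$\xi_{\mathsf e}=\gamma_{\mathsf e}^*I_U-I_P,\qquad \operatorname{Av}=\frac1{6|T|}\sum_{\mathsf e\ \rm mod\ periods},\qquad \bar\xi=\operatorname{Av}\xi_{\mathsf e}.$$
Good zeros are uniformly separated. Also, $\gamma_z\gamma_{\mathsf e}$ lies within $O(d(z))$ of the identity in $\Gamma\backslash SE(2)$. So Lemma 5.1 gives, for each $l$,
$$\operatorname{Av}\|\xi_{\mathsf e}\|^2_{C^l(B_R)}\le\operatorname{poly}(R)\,\delta^2 .\tag{5.4}$$
In particular, the edges for which this norm exceeds a fixed threshold have total weight at most $\operatorname{poly}(R)\delta^2$.

**Step 1: reduction to $\bar\xi$.** We claim that
$$[F]_U-[F]_P=\mathcal L_F(\bar\xi)+O(\operatorname{poly}(R)\delta^2),\tag{5.5}$$
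where $\mathcal L_F$ is linear and $|\mathcal L_F(\xi)|\le\operatorname{poly}(R)\|\xi\|_{C^l(B_{R+5})}$ for some fixed $l$.

Let $F_0(x)$ be the average of $F(\gamma^*U)-[F]_P$ over the motions with $\gamma(0)=x$. Choose a smooth radial function $\chi\ge0$, supported in $B_1$ and positive on $B_{0.9}$. For a good zero $z$, put
$$\chi_z(x)=\frac{\chi(x-z)}{\sum_{u(z')=0}\chi(x-z')} .$$
The covering radius of $\Lambda$ is less than $0.7$. So these functions sum to one at $x$ whenever $d<d_0$ on $B_1(x)$. By Lemma 5.1, the remaining set has relative measure $O(\delta^2)$. Therefore
$$[F]_U-[F]_P=\operatorname{Av}\int\chi_zF_0+O(\delta^2).$$

By (5.2) and the implicit function theorem for the zeros, $\int\chi_zF_0$ is a $C^2$ function of $\xi_{\mathsf e}$ in a ball of fixed radius in $C^l(B_{R+5})$. Its first two derivatives are bounded by $\operatorname{poly}(R)$.

This function vanishes at $\xi_{\mathsf e}=0$, because for $P$ it is the integral of $F_0$ over one cell. Let $\mathcal L_F$ be its derivative there. Taylor's formula and (5.4) give (5.5).

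It remains to prove that $\|\bar\xi\|_{C^l(B_R)}\le\operatorname{poly}(R)\delta^2$. Put
$$s=\|\bar\xi\|_{C^1(B_5)}+\delta^2 .$$

**Step 2: $\bar\xi$ almost solves the linearized equations.** Let $\mathcal S$ be the linearization at $P$ of the reconstruction map (5.2). It is a first-order differential operator.

Fix a disc. For edges with $\xi_{\mathsf e}$ small on that disc, the adapted gauge gives $\gamma_{\mathsf e}^*U-P=\mathcal S\xi_{\mathsf e}$ up to a quadratic error. Expand (2.4) and the definition of $I$ to first order, average, and apply (5.4). The other edges contribute $O(\delta^2)$.

We find that $\mathcal S\bar\xi$ solves the linearization of (2.4) at $P$, and that $\bar\xi$ is the corresponding variation of $I$. Both statements hold up to errors $O(\delta^2)$ in every $C^l$ norm on the disc. The linear version of the proof of (5.3) now gives
$$\|\bar\xi\|_{C^l(B_4)}\le C_l\,s .\tag{5.6}$$

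**Step 3: $\bar\xi$ is almost invariant.** Let $\gamma$ be one of the two generators of $\Gamma$. To an edge $\mathsf e=(z,z')$ we associate a new edge $\mathsf e'$:

- for the rotation, $\mathsf e'$ is the next edge around $z$;
- for the translation, $\mathsf e'=(z',z'')$, where $z''$ is the neighbour of $z'$ opposite to $z$.

This map is injective, and it is defined unless $\|\xi_{\mathsf e}\|_{C^1(B_7)}\ge d_0$. There are finitely many edges modulo periods. So the edges missing from its domain, and those missing from its image, both have weight $O(\delta^2)$.

We have $\gamma_{\mathsf e'}=\gamma_{\mathsf e}\gamma\gamma'$, where $\gamma'$ lies within $C\|\xi_{\mathsf e}\|_{C^1(B_5)}$ of the identity. Hence
$$\xi_{\mathsf e'}=\gamma'^*\gamma^*\xi_{\mathsf e}+(\gamma'^*I_P-I_P).$$
Let $\mathcal T_P$ be the space of infinitesimal rigid motions of $I_P$. Expanding in $\gamma'$ and averaging gives
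$$\|\gamma^*\bar\xi-\bar\xi-\mathfrak t_\gamma\|_{C^l(B_R)}\le\operatorname{poly}(R)\,\delta^2,\tag{5.7}$$
with $\mathfrak t_\gamma\in\mathcal T_P$ independent of $l$ and $R$.

The space $\mathcal T_P$ is $\Gamma$-invariant, so (5.7) follows for each fixed $\gamma\in\Gamma$. For the six shortest translations, restricting to $B_2$ shows that $\mathfrak t_\gamma=O(s)$. Summing (5.7) along lattice paths and using (5.6), we obtain
$$\|\bar\xi\|_{C^l(B_R)}\le\operatorname{poly}(R)\,s .\tag{5.8}$$

**Step 4: $s=O(\delta^2)$.** Suppose instead that $\delta^2/s\to0$ along a subsequence. By (5.8), a further subsequence of $\bar\xi/s$ converges locally smoothly to a nonzero, polynomially bounded field $\dot I$.

By Step 2, $\dot I$ comes from a solution of the limit system linearized at $P_0$. We gauge away $\dot A$, so that $\dot u\in\mathcal L$.

By (5.7), $\dot\rho\circ\gamma-\dot\rho\in\mathcal T$ for all $\gamma\in\Gamma$. In every frame $\gamma_{\mathsf e}$, one zero lies at the origin and the zero near $\ell$ is real. Linearizing these two conditions and averaging gives $\mathsf v(0)=0$ and $\mathsf v(\ell)\in\mathbb R$.

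Lemmas 4.4 and 2.1 now give $\dot\rho=q\rho_0$ and $\dot\beta=q\beta_0$ for a constant $q$. In particular, the zeros do not move.

Apply (5.5) to $F=\beta$ and divide by $s$. The left side vanishes by (5.1). In the limit,
$$0=\int\chi_0\,\dot\beta=q\langle\beta_0\rangle=q .$$
So $\dot\rho=0$, and Lemma 2.1 gives $\dot I=0$. This is a contradiction.

Hence $s=O(\delta^2)$. Estimates (5.8) and (5.5) complete the proof. ∎

## 6. Proof of Proposition 3.4

We continue with the sequence of Section 5.

### 6.1 Limiting correlations

For an observable $F$, put
$$\mathbb L(F)=\lim_j\ \delta^{-2}\big([F]_U-[F]_P\big).$$
We need only finitely many families of observables, each parametrized by its points. The derivative of an observable with respect to a point is an observable plus a line integral of observables, the latter coming from the curvature.

By Proposition 5.2 and the Arzelà–Ascoli theorem, these limits exist locally uniformly along a subsequence, with polynomial bounds. Again by Proposition 5.2, terms containing a factor $t\mathcal R$ contribute zero. So the limiting correlation functions satisfy the equations (2.4) with $t=0$ exactly.

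Let $\tilde u(x)$ be $u(x)$ transported to the origin; this is $u$ in the radial gauge. In that gauge
$$D_+=2\bar\partial+x\int_0^1s\,(\operatorname{curl}A)(sx)\,ds .$$
Hence (2.4a) shows that
$$\Xi(z,w)=\mathbb L\Big(\tilde u(\tfrac z2)\,\tilde u(-\tfrac z2)\,\overline{\tilde u(\tfrac w2)\,\tilde u(-\tfrac w2)}\Big)$$
satisfies $(2\bar\partial_z+\frac\pi2z)\Xi=0$, and the conjugate equation in $w$. It is even in each variable, so Lemma 4.1 applies.

The diagonal of $\Xi$ is the radial function $\mathcal C(x)=\mathbb L(\rho(0)\rho(x))$. Therefore
$$\hat{\mathcal C}=G_1\Sigma,\qquad \Sigma\in\mathcal S'\text{ radial},\qquad \hat\Sigma=\Sigma .$$

### 6.2 Positivity

Put $r_U=\langle\rho\rangle_U$ and $r_P=\langle\rho\rangle_P$, so that $r_P\to r$. By Proposition 5.2 and the boundedness of $\delta$, we may assume that
$$\tau=\lim\delta^{-2}(r_U-r_P)^2\ \ge0$$
exists and is finite. Then $\delta^{-2}(r_U^2-r_P^2)\to2r\,\mathbb L(\rho)+\tau$.

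For radial Schwartz functions $f$, define
$$\Sigma'(f)=\Sigma(f)-\big(2r\,\mathbb L(\rho)+\tau\big)\sum_{\nu\in\Lambda^*}f(\nu).$$
By Poisson summation, $\Sigma'(\hat f)=\Sigma'(f)$.

Let $\rho_k$ be the Fourier coefficients of $\rho_U$. The density $\rho_P$ is exactly $\Lambda$-periodic. So if $f$ vanishes on $\Lambda^*\setminus\{0\}$, Parseval's identity gives
$$\Sigma'(G_1f)=\lim\ \delta^{-2}\sum_{k\ne0}f(k)\,|\rho_k|^2 .\tag{6.1}$$
It follows that $\Sigma'$ is nonnegative on every nonnegative radial Schwartz function that vanishes on $\Lambda^*\setminus\{0\}$. Indeed, this is immediate for compactly supported functions, and radial cutoffs converge in $\mathcal S$.

By (C1) and self-duality, for every $\alpha\ge1$,
$$\Sigma'(G_\alpha)=\Sigma'(G_\alpha-f_\alpha)+\Sigma'(\hat f_\alpha)\ \ge\ \Sigma'(G_\alpha-f_\alpha)\ \ge\ 0 .\tag{6.2}$$

### 6.3 The energy inequality

Let $h_0$ be the constant value of $h$ in $P_0$, and put $\Theta=\sum_{\nu\in\Lambda^*}V(\nu)>0$. Multiply $D_-\eta_0=(K\rho_0-h_0)u_0$ by $\bar u_0$ and average. This gives $h_0=r\Theta$.

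The solutions $U$ and $P$ have the same mean field, and $\langle\mathcal E\rangle_U\le\langle\mathcal E\rangle_P$. So (2.5) yields
$$c_0\,\mathbb L\big((h-h_0)^2\big)+c_1\big(\mathbb L(\mathcal V\rho)-2h_0\,\mathbb L(\rho)\big)\le0 .\tag{6.3}$$

*The first term is nonnegative.* By (2.4a), the function $x\mapsto\mathbb L\big((h(0)-h_0)(h(x)-h_0)\big)$ is constant. Integrate it against the inverse Fourier transform of $p^2$. Parseval's identity shows that the constant is at least
$$\liminf\ \delta^{-2}\Big[(\langle h\rangle_U-h_0)^2-(\langle h\rangle_P-h_0)^2\Big].$$
The bracket is at least $2(\langle h\rangle_P-h_0)(\langle h\rangle_U-\langle h\rangle_P)$. The first factor tends to zero and the second is $O(\delta^2)$. This proves the claim.

*We have $\mathbb L(\mathcal V\rho)=(K\mathcal C)(0)=\Sigma(V)$.* In GL this is immediate. In WS, the functions $\mathcal C_n(x)=\mathbb L(\rho(0)n(x))$ and $\mathcal C_\phi(x)=\mathbb L(\rho(0)\phi(x))$ are polynomially bounded. By (2.4b) they satisfy
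$$(-\Delta+M_Z^2)\,\mathcal C_n=M_Z^2\,\mathcal C,\qquad (-\Delta+M_H^2)\,\mathcal C_\phi=-\varphi_0\,\mathcal C .$$
Solving these equations in $\mathcal S'$ gives the formula.

Since $h_0=r\Theta$, inequality (6.3) now implies
$$\Sigma'(V)+\Theta\,\tau\le0 .$$
By (2.7) and (6.2), both terms are nonnegative. Hence $\tau=0$ and $\Sigma'(V)=0$.

We deduce that $\Sigma'(G_1p^2)=0$, separately in the two models.

- **WS.** The weight in (2.7) is positive, so $\Sigma'(G_\alpha)=0$ for all $\alpha\ge1$. Differentiating at $\alpha=1$ gives $\Sigma'(|k|^{2l}G_1)=0$ for every $l$. These functions span a dense subspace of the radial Schwartz functions. Hence $\Sigma'=0$.
- **GL.** By (6.2), $\Sigma'(G_1-f_1)=0$. By (C2), $0\le G_1p^2\le C(G_1-f_1)$. Positivity gives the claim.

Put $\mathsf D=\check p*\rho_U-r_P$. By (6.1) and $\tau=0$,
$$\langle\mathsf D^2\rangle=o(\delta^2).\tag{6.4}$$

### 6.4 The contradiction

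By (6.4), there are numbers $\varkappa_j\to0$, $\varkappa_j>0$, with $\langle\mathsf D^2\rangle\le\varkappa_j\delta^2$. Consider the inequality
$$\int_{\mathbb R^2}\frac{(d^2+\varkappa_j^{-1}\mathsf D^2)(x_j+x)}{(1+|x|)^3}\,dx\ \le\ C\,d(x_j)^2 .\tag{6.5}$$
The average of its left side over $x_j\in T$ is at most a constant times $\langle d^2\rangle$. So, for a sufficiently large fixed $C$, there is a point $x_j$ that satisfies (6.5) and has $d_j:=d(x_j)>0$.

Apply a rigid motion to $U$ so that $x_j$ stays bounded and the best lattice at $x_j$ is $P$ itself. Lemma 5.1 and (6.5) give
$$\|I_U-I_P\|_{C^l(B_R)}\le\operatorname{poly}(R)\,d_j,\qquad \mathsf D/d_j\to0\ \text{ in }L^2_{\rm loc}.\tag{6.6}$$

First we show that $d_j\to0$. Every subsequential limit of $U$ is a bounded solution of the limit system, and by (6.6) it satisfies $\check p*\rho=r$. By Lemmas 4.2 and 2.1, it is a copy of $P_0$. Hence $d_j\to0$.

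Now, by (6.6), a subsequence of $(I_U-I_P)/d_j$ converges locally smoothly to a polynomially bounded field $\dot I$. By (5.2), this field comes from a solution of the limit system linearized at $P_0$.

Since $\check p*\rho_P=r_P$, we have $\mathsf D=\check p*(\rho_U-\rho_P)$. So (6.6) gives $\check p*\dot\rho=0$. By Lemmas 4.3 and 2.1,
$$\dot I=\frac{d}{ds}\Big|_{s=0}\gamma(s)^*I_{P_0}$$
for some one-parameter group $\gamma(s)$ of rigid motions. It follows that
$$\|I_U-\gamma(d_j)^*I_P\|_{C^1(B_5(x_j))}=o(d_j).$$
This contradicts the definition of $d_j$ as a minimum.

Proposition 3.4 is proved, and with it Theorem 1. ∎

## References

[A] A. A. Abrikosov, *On the magnetic properties of superconductors of the second group*, Sov. Phys. JETP 5 (1957).

[AO] J. Ambjørn and P. Olesen, *On electroweak magnetism*, Nucl. Phys. B 315 (1989).

[AS] A. Aftalion and S. Serfaty, *Lowest Landau level approach in superconductivity for the Abrikosov lattice close to $H_{c_2}$*, Selecta Math. 13 (2007).

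[C] Q. Cheng, *The Abrikosov ratio in the lowest Landau level: sharp values, rigidity, and stability*, arXiv:2612.12459.

[CK] H. Cohn and A. Kumar, *Universally optimal distribution of points on spheres*, J. Amer. Math. Soc. 20 (2007).

[DS] G. Di Fratta and V. V. Slastikov, *The triangular Abrikosov constant and the Thomas–Fermi Γ-limit of rotating Bose–Einstein condensates*, arXiv:2611.17543.

[G] S. M. Girvin, *Anomalous quantum Hall effect and two-dimensional classical plasmas*, Phys. Rev. B 30 (1984).

[GS] A. Gardner and I. M. Sigal, *Instability of electroweak homogeneous vacua in strong magnetic fields*, arXiv:2211.00769.

[H] F. D. M. Haldane, *Self-duality and long-wavelength behavior of the Landau-level guiding-center structure function, and the shear modulus of fractional quantum Hall fluids*, preprint (2011).

[KRA] W. H. Kleiner, L. M. Roth and S. H. Autler, *Bulk solution of Ginzburg–Landau equations for type II superconductors: upper critical field region*, Phys. Rev. 133 (1964).

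[MT] S. W. MacDowell and O. Törnkvist, *Structure of the ground state of the electroweak gauge theory in a strong magnetic field*, Phys. Rev. D 45 (1992).

[O] F. Odeh, *Existence and bifurcation theorems for the Ginzburg–Landau equations*, J. Math. Phys. 8 (1967).

[OA1] OpenAI, *Universal optimality of the triangular lattice*, preprint, 23 September 2026, github.com/openai/math.

[OA2] OpenAI, *An atomic certificate for triangular-lattice universal optimality*, preprint, 26 September 2026, github.com/openai/math.

[SS] E. Sandier and S. Serfaty, *From the Ginzburg–Landau model to vortex lattice problems*, Comm. Math. Phys. 313 (2012).

[ST] I. M. Sigal and T. Tzaneteas, *On stability of Abrikosov vortex lattices*, Adv. Math. 326 (2018).

[SY] J. Spruck and Y. Yang, *On multivortices in the electroweak theory I: existence of periodic solutions*, Comm. Math. Phys. 144 (1992).

[T] F. Theil, *A proof of crystallization in two dimensions*, Comm. Math. Phys. 262 (2006).

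[TS] T. Tzaneteas and I. M. Sigal, *Abrikosov lattice solutions of the Ginzburg–Landau equations*, Contemp. Math. 535 (2011).

[U] K. Uhlenbeck, *Connections with $L^p$ bounds on curvature*, Comm. Math. Phys. 83 (1982).
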